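\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem*{conv}{Convention}
\theoremstyle{plain}
\newtheorem*{Theorem}{Main Theorem}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Pro}[Def]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\f}[1]{f^{\circ #1}}
\newcommand{\ii}{\mathrm{i}}

\title[Line fields for exponential maps]{Absence of invariant line fields\\ for non-renormalizable exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Yoccoz, a quadratic polynomial with an invariant line field on its Julia set is infinitely renormalizable. We prove a counterpart for exponential maps: a map with only repelling cycles that is non-renormalizable with respect to some puzzle has no invariant line field. Nothing is assumed about the recurrence or the growth of the singular orbit. Hence density of hyperbolicity in the exponential family can fail only at maps that are infinitely renormalizable, or whose singular value cannot be separated from one of its iterates by any puzzle.

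Exponential puzzle pieces are unbounded, so there are no annuli between them. In place of bounds on moduli we prove a pointwise expansion estimate, obtained by counting hyperbolic area.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the rigidity of exponential maps $E_\lambda\colon z\mapsto\lambda\exp(z)$ whose singular value $0$ may be recurrent. Pfrang, Rothgang, and Schleicher \cite{PRS} classified the post-singularly finite exponential maps by Homotopy Hubbard Trees, which they built from periodic and preperiodic dynamic rays separating the singular orbit. They view these maps as landmarks from which all of parameter space should be understood. For this to work, there must be no open sets of non-hyperbolic maps hidden between the landmarks: hyperbolicity must be dense. We show that separating rays rule out such open sets also when the singular orbit is infinite.

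Finitely many cycles of periodic rays, together with their landing points and iterated preimages, cut the plane into \emph{puzzle pieces}. The map is \emph{non-renormalizable} with respect to this puzzle if every point $E_\lambda^{\circ q}(0)$, $q\geq1$, lies outside some piece containing $0$.

\begin{Theorem}
Let $E_\lambda$ have only repelling cycles and be non-renormalizable with respect to some puzzle. Then $E_\lambda$ has no invariant line field, and $\lambda$ is a limit of hyperbolic parameters. In particular, every map in a non-hyperbolic component of the exponential family is infinitely renormalizable or combinatorially neutral.
\end{Theorem}

Since the puzzle may be chosen freely, the map may well be renormalizable with respect to coarser puzzles. \emph{Combinatorially neutral} means that there is a single $q$ for which no puzzle separates $0$ from $E_\lambda^{\circ q}(0)$; see Definition~\ref{def:renorm}. This is how maps with an attracting or irrationally indifferent cycle behave. We do not treat the two remaining classes, so density of hyperbolicity itself stays open.\\

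\textit{Background and relevance.}
Density of hyperbolicity for exponential maps was conjectured by Eremenko and Lyubich; see \cite{RS} for a comparison with the Mandelbrot set. For quadratic polynomials, Yoccoz reduced the problem to infinitely renormalizable maps \cite{H,McM}. For $z^d+c$, the same reduction was achieved by Kahn and Lyubich \cite{KL} and by Avila, Kahn, Lyubich, and Shen \cite{AKLS}. These proofs estimate moduli of annuli between puzzle pieces, with constants depending on $d$. For exponential maps the degree is infinite and all pieces reach $\infty$. Moreover, a recurrent singular orbit is unbounded, so the pieces cannot be truncated.

The post-singularly finite theory is well developed; van Strien \cite{vS} has recently extended Thurston's characterization to all entire maps. Beyond it, the rigidity results in the literature restrict the recurrence of the singular value. Benini proved combinatorial rigidity for post-singularly finite and for combinatorially non-recurrent exponential maps \cite{Be1,Be2}. Invariant line fields do not exist on the escaping set \cite{Re2}, nor for maps with bounded post-singular set \cite{RvS}. Instability is also known under summability and Collet--Eckmann type conditions \cite{MS,UZ}. The Main Theorem needs no such condition. It includes persistently recurrent combinatorics, such as Fibonacci combinatorics, and external addresses of any size.

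Several ideas below have earlier sources. Lemma~\ref{lem:returns} adapts the modified principal nest of \cite{KL}, where a priori bounds are also derived from many disjoint images of one piece. Rescaling a line field at a point of approximate continuity is a standard technique \cite{McM}. Playing the area $2\pi$ of one puncture against many disjoint iterates is a device that we recall from recent proofs of the no wandering domains theorem (Z.~Ye; N.~Prochorov, L.~Rempe, and J.~Waterman). This last attribution is from memory, and no result of those works is used.\\

\textit{Structure of the article.}
Section~\ref{sec:background} lists the known results that we need. In Section~\ref{sec:puzzles}, we define puzzles and find arbitrarily deep pieces whose return time is at least proportional to their depth.

Section~\ref{sec:area} contains the a priori bound. The return map to such a piece is uniformly expanding outside a hyperbolic disk of fixed radius around the singular value.

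In Section~\ref{sec:charts}, we show that almost every orbit enters this disk, and we study the limits of first entry maps. Section~\ref{sec:linefields} shows that these limits are incompatible with a line field. Open questions are collected in Section~\ref{sec:outlook}.\\

\textit{Notation and terminology.}
We write $f=E_\lambda$ and $x_i=\f{i}(x)$. The imaginary unit is $\ii$, the unit disk is $\D$, and the right half plane is $\HH$. The Euclidean disk of radius $r$ around $x$ is $D(x,r)$. Hyperbolic metrics have curvature $-1$, and $\rho_U$ is the hyperbolic density of $U$.

\section{Background on exponential maps and hyperbolic geometry}
\label{sec:background}

A periodic dynamic ray is an injective curve $g_{\underline s}\colon(0,\infty)\to\C$ of escaping points, labeled by a periodic integer sequence $\underline s=s_1s_2\ldots$, its external address. Different rays are disjoint. By \cite{SZ}, we have $f(g_{\underline s}(t))=g_{\sigma(\underline s)}(e^t-1)$, where $\sigma$ is the shift, and
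\begin{equation}\label{eq:rays}
\Re g_{\underline s}(t)\to+\infty,\qquad \Im g_{\underline s}(t)\to 2\pi s_1-\Im\log\lambda\qquad(t\to\infty).
\end{equation}

For holomorphic $\varphi$, write $\varphi^*\mu=(\mu\circ\varphi)\,\overline{\varphi'}/\varphi'$. An \emph{invariant line field} is a measurable function $\mu$ on $\C$ with $|\mu|\in\{0,1\}$ and $f^*\mu=\mu$ almost everywhere that is non-zero on a set of positive area. A parameter is \emph{hyperbolic} if the map has an attracting cycle. A \emph{non-hyperbolic component} is a component of the complement of the closure of the set of hyperbolic parameters.

\begin{Pro}[Standard facts]\label{pro:standard}\
\begin{enumerate}
\item If all cycles of $f$ are repelling, then the Julia set of $f$ is $\C$.
\item The escaping set of $f$ has zero area.
\item If $\lambda$ lies in a non-hyperbolic component, then all cycles of $f$ are repelling and $f$ has an invariant line field.
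\end{enumerate}
\end{Pro}

For (1) and (2), see \cite{EL}. For (3), hyperbolic parameters accumulate on the whole bifurcation locus \cite{RS}, so $f$ is stable and its cycles are repelling. Its Julia set $\C$ moves holomorphically \cite{EL,MSS}, which gives quasiconformal conjugacies to nearby maps. These are not affine, and the normalized Beltrami coefficient of any of them is an invariant line field.

We will use that $\rho_U(x)\leq 2/\dist(x,\partial U)$, and that $\rho_U(x)\geq 1/(2\dist(x,\partial U))$ if $U$ is simply connected. The \emph{loss} of a holomorphic map $\varphi\colon U\to U'$ at $x$ is
\[
\log\frac{\rho_U(x)}{\rho_{U'}(\varphi(x))\,|\varphi'(x)|}\geq0 .
\]
Losses add under composition.

\begin{Lem}[Landau's lemma]\label{lem:landau}
For every $L>0$ there are finite radii $R_1(L)\geq R_2(L)>0$ with the following property. Let $\varphi$ be a holomorphic map between simply connected hyperbolic domains with loss at most $L$ at $x$. Then $\varphi$ is injective on the hyperbolic disk of radius $R_1(L)$ around $x$, and the image of this disk contains the hyperbolic disk of radius $R_2(L)$ around $\varphi(x)$. Moreover, $R_2(L)\geq\frac12\log(1/L)-O(1)$ as $L\to0$.\qed
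\end{Lem}

In $\D$ with base points $0$, the corresponding Euclidean radii are $r$ and $r^2$, where $r=e^{-L}/(1+\sqrt{1-e^{-2L}})$.

\section{Puzzles}
\label{sec:puzzles}

\begin{Def}[Puzzles and pieces]
A \emph{puzzle} is a non-empty set $\Gamma$, disjoint from the singular orbit, that consists of finitely many cycles of periodic rays landing at repelling points, together with these points. Set $\Gamma_n:=f^{-n}(\Gamma)$. The components of $\C\setminus\Gamma_n$ are the \emph{pieces of depth $n$}. We write $\Omega_n(x)$ for the piece of depth $n$ containing $x$, and $V_n:=\Omega_n(0)$.
\end{Def}

The sets $\Gamma_n$ increase with $n$. Pieces of depth $0$ are simply connected because $\Gamma\cup\{\infty\}$ is connected. Each component of the preimage of a piece $\Omega\not\ni0$ is mapped conformally onto $\Omega$. The preimage of $V_n$ is a single piece, and it is a universal cover of $V_n\setminus\{0\}$. Hence all pieces are simply connected.

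\begin{Def}[Renormalization]\label{def:renorm}
The map $f$ is \emph{renormalizable} with respect to $\Gamma$ if $\f{q}(0)\in\bigcap_nV_n$ for some $q\geq1$. The least such $q$ is the \emph{period}. We call $f$ \emph{infinitely renormalizable} if arbitrarily large periods occur as $\Gamma$ varies. We call it \emph{combinatorially neutral} if there is one $q\geq 1$ with $\f{q}(0)\in\bigcap_nV_n$ for all puzzles.
\end{Def}

This is the usual definition by a periodic tableau \cite{H}; polynomial-like restrictions are not available for exponential maps. The union of two puzzles is a puzzle with smaller pieces. Hence a map that is renormalizable with respect to every puzzle is infinitely renormalizable or combinatorially neutral: if the periods are bounded, the largest one works for all puzzles.

\begin{conv}
From now on, $f$ has only repelling cycles and is non-renormalizable with respect to a fixed puzzle $\Gamma$. Constants may depend on $f$ and $\Gamma$.
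\end{conv}

Since the Julia set is $\C$, Montel's theorem shows that
\begin{equation}\label{eq:dense}
\dist(x,\Gamma_n)\to0\quad\text{locally uniformly in $x$ as $n\to\infty$.}
\end{equation}
Let $q(n)$ be the least $i\geq1$ with $\f{i}(V_n)\cap V_n\neq\emptyset$. It is non-decreasing in $n$.

\begin{Lem}[Pieces with long return time]\label{lem:returns}
There are infinitely many $a$ with $q(a)\geq a/5$.
\end{Lem}

\begin{proof}
If the singular value never returns to some $V_b$, then $q(n)>n-b$ for $n\geq b$, and we are done. So assume that it returns to every $V_b$.

Fix $b$ and let $m$ be the first return time of $0$ to $V_b$. All points of $V_{b+m}$ have first return time $m$ to $V_b$, and $\f{m}\colon V_{b+m}\to V_b\setminus\{0\}$ is a universal covering. In particular, for $n\geq b$ the preimage of $V_n$ under this covering is a single piece. If all points $\f{km}(0)$ were in $V_{b+m}$, induction on $l$ would show that they are all in $V_{b+lm}$ for every $l$. This contradicts non-renormalizability. So there is a least $k\geq1$ with $\f{km}(0)\notin V_{b+m}$.

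Set $b':=b+(k+1)m$. Every $x\in V_{b'}$ leaves $V_{b+m}$ after exactly $k$ iterations of $\f{m}$. Up to time $km$, its returns to $V_b$ are $x_m,x_{2m},\dots,x_{km}$. These points leave $V_{b+m}$ after fewer than $k$ iterations, so none of them is in $V_{b'}$. Therefore
\[
q(b')\geq km+q(b)\geq 2q(b)\qquad\text{and}\qquad b'\leq b+2q(b').
\]
Iterating $b\mapsto b'$ gives depths $b_0<b_1<\dots$ with $q(b_l)\to\infty$ and $b_l\leq b_0+4q(b_l)$.
\end{proof}

Let $\rho_n$ and $\rho_n^*$ be the hyperbolic densities of $\C\setminus\Gamma_n$ and of $\C\setminus(\Gamma_n\cup\{0\})$, taken componentwise. Let $\chi_n\colon V_n\to\D$ be conformal with $\chi_n(0)=0$. Set $t_n:=-\log|\chi_n|$ on $V_n$ and $t_n:=0$ on the other pieces. Finally, set $\ell_n:=\log(\rho_n^*/\rho_n)$.

\begin{Lem}[The cost of the singular value]\label{lem:cost}\
\begin{enumerate}
\item On $V_n$ we have $\ell_n=\log(\sinh t_n/t_n)\leq t_n^2/6$, and elsewhere $\ell_n=0$. Where they are defined, $\rho_n$ increases with $n$, while $t_n$ and $\ell_n$ decrease.
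\item For $j\leq n$, the loss of $\f{j}\colon\Omega_n(x)\to\Omega_{n-j}(x_j)$ at $x$ is $\sum_{i=1}^j\ell_{n-i}(x_i)$.
\item The integral of $(\rho_n^*)^2-\rho_n^2$ over $\C\setminus\Gamma_n$ equals $2\pi$.
\end{enumerate}
\end{Lem}

\begin{proof}
At a point of modulus $e^{-t}$, the densities of $\D$ and $\D\setminus\{0\}$ are $e^t/\sinh t$ and $e^t/t$. Together with the Schwarz lemma, this gives (1). The integral in (3) is $2\pi\int_0^\infty(t^{-2}-\sinh^{-2}t)\,dt=2\pi$. Since $f\colon\C\setminus\Gamma_{n+1}\to\C\setminus(\Gamma_n\cup\{0\})$ is a covering, we have
\begin{equation}\label{eq:cover}
\rho_{n+1}=(\rho_n^*\circ f)\,|f'| ,
\end{equation}
and (2) follows.
\end{proof}

\section{The area argument: expansion away from the singular value}
\label{sec:area}

We first prove an estimate at depth $0$, where the geometry is fixed. The area argument then transfers it to the pieces of Lemma~\ref{lem:returns}, with constants that do not depend on the depth.

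Let $p$ be a common period of the rays in $\Gamma$. By \eqref{eq:rays}, $\Gamma$ lies in a horizontal half strip that extends to the right. The restriction $f|_\Gamma$ is a homeomorphism of $\Gamma$. An orbit in $\Gamma$ spends only a bounded time between a neighborhood of the repelling cycles and the far right, where $|f'|=|f|$ is large. Hence there is $c_0>0$ with
\begin{equation}\label{eq:expGamma}
|(\f{k})'(\zeta)|\geq c_0e^{c_0k}\qquad\text{for all }\zeta\in\Gamma,\ k\geq0 .
\end{equation}

\begin{Lem}[Shadowing the puzzle]\label{lem:shadow}
There is $\eta_0\in(0,1)$ such that the following holds for all $N$.
\begin{enumerate}
\item If $\zeta\in\Gamma$, $u\in\Gamma_N$, and $|u_l-\zeta_l|\leq\eta_0$ for $0\leq l\leq N+p$, then $u\in\Gamma$.
\item If $q(N)>p$, then $\overline{V_N}\cap\Gamma=\emptyset$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By induction, we may assume $u_1\in\Gamma$. Let $u'$ be the preimage of $u_1$ in $\Gamma$. Since $u'-u\in2\pi\ii\mathbb Z$, it suffices to show $|u'-\zeta|\leq2$.

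Suppose first that $|\zeta_1|$ exceeds a large constant. By \eqref{eq:rays}, the addresses of the rays through $u_1$ and $\zeta_1$ share their first $p$ entries, so they are equal. Then $u'$ and $\zeta$ lie far out on one ray, and $\Re u'=\Re u$. The claim follows from \eqref{eq:rays}. For the remaining $\zeta_1$ it holds for small $\eta_0$, because $(f|_\Gamma)^{-1}$ is uniformly continuous on bounded sets.

(2) By (1), the sets $\Gamma_N$ and $\Gamma$ agree near every point of $\Gamma$. So if $\overline{V_N}$ meets $\Gamma$, then $V_N$ borders some ray of $\Gamma$ along one entire side. The map $\f{p}$ preserves this ray and each of its sides. Hence $q(N)\leq p$.
\end{proof}

\begin{Pro}[Definite gain at depth zero]\label{pro:top}
There are $c>0$ and $a_0$ such that
\[
\rho_{i+a}(x)\geq(1+c)\,\rho_0(x)\qquad\text{whenever } a\geq a_0,\ i\geq0,\text{ and } x_i\in V_a .
\]
\end{Pro}

\begin{proof}
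By Lemma~\ref{lem:landau}, applied to the inclusion $\Omega_{i+a}(x)\subset\Omega_0(x)$, it suffices to find a point of $\Gamma_{i+a}$ at bounded hyperbolic distance from $x$ in $\Omega_0(x)$. Fix $N$ with $q(N)>p$, and let $a\geq N$.

Let $\zeta\in\Gamma$ be closest to $x$. Set $\delta:=|x-\zeta|$ and $d_l:=\delta\,|(\f{l})'(\zeta)|$. We have
\[
\frac{(\f{k})'(u)}{(\f{k})'(\zeta)}=\exp\Big(\sum_{l<k}(u_l-\zeta_l)\Big),
\]
and $\sum_{l<k}d_l=O(d_{k-1})$ by \eqref{eq:expGamma}. By induction, there is a constant $\eta\in(0,\eta_0/100)$ with the following property. If $d_l\leq\eta$ for all $l<k$, then
\begin{equation}\label{eq:affine}
\Big|\frac{(\f{l})'(u)}{(\f{l})'(\zeta)}-1\Big|\leq\frac1{10}
\quad\text{and}\quad |u_l-\zeta_l|\leq3d_l
\qquad\text{for } u\in D(\zeta,2\delta),\ l\leq k .
\end{equation}
In particular, $\f{k}(D(x,\delta/2))\supset D(x_k,d_k/4)$.

Let $k\geq 0$ be minimal with $d_k>\eta$. We claim that $k\leq i+N+p$. Otherwise, by \eqref{eq:affine} and Lemma~\ref{lem:shadow}(1), the image of the segment $[x,\zeta]$ under $\f{i}$ meets $\Gamma_N$ only in points of $\Gamma$. This curve joins $V_N$ to $\Gamma$, which contradicts Lemma~\ref{lem:shadow}(2).

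Let $C_1$ be a large constant. Call a Euclidean disk \emph{large} if
\begin{itemize}
\item its radius is at least $25$ and its center has real part at least $-C_1$, or
\item its radius is at least $\eta/4$ and its center has modulus at most $C_1$.
\end{itemize}
There is $N'$ such that every large disk meets $\Gamma_{N'}$. Indeed, the image of a large disk far to the right contains a big circle around $0$, which meets $\Gamma$. For the other large disks, use \eqref{eq:dense} and the $2\pi\ii$-periodicity of $\Gamma_n$ for $n\geq1$.

We now find $x'$ at bounded hyperbolic distance from $x$ such that $\f{k}$ or $\f{(k+1)}$ maps $D(x',\dist(x',\Gamma)/2)$ over a large disk. This proves the proposition with $a_0=N+p+1+N'$.

\emph{Case 1: $d_k\geq100$ and $k\geq1$.} Since $d_k=d_{k-1}|\zeta_k|\leq\eta|\zeta_k|$, we have $|x_k-\zeta_k|\leq3\eta|\zeta_k|$. Hence $\Re x_k\geq-C_1$, and we take $x'=x$.

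\emph{Case 2: $d_k\geq100$ and $k=0$.} If $\Re x\geq-C_1$, take $x'=x$. Otherwise take $x'=\ii|x|$. The circular arc from $x$ to $x'$ in the left half plane has distance at least $|x|/2\geq100$ from $\Gamma$, so its hyperbolic length is bounded.

\emph{Case 3: $d_k<100$.} Let $x'\in[x,\zeta]$ be the point with $|x'-\zeta|=\delta\eta/d_k$. Its hyperbolic distance from $x$ is at most $2\log(100/\eta)$, and $\zeta$ is still a closest point of $\Gamma$. For $x'$, the new value of $d_k$ is $\eta$. If $|\zeta_{k+1}|\geq100/\eta$, then Case~1 applies to $x'$ at time $k+1$. Otherwise $\zeta_k$ lies in a fixed bounded set, so $D(x'_k,\eta/4)$ is large.
\end{proof}

We call a depth $a$ \emph{good} if $a\geq a_0$ and $q(a)\geq a/5$. The next theorem is our substitute for complex bounds.

\begin{Thm}[Uniform expansion]\label{thm:expansion}
There are $\tau\in(0,1/2]$ and $\Lambda>1$ such that the following holds for every good depth $a$. Let $x\in V_a$, let $j$ be the time of its sixth return to $V_a$, and assume $t_a(x_i)\leq\tau$ for $1\leq i\leq j$. Then
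\[
\rho_a(x_j)\,|(\f{j})'(x)|\geq\Lambda\,\rho_a(x).
\]
\end{Thm}

\begin{proof}
Choose $\varepsilon>0$ with $(1+\varepsilon)/\sqrt{1-\varepsilon}<1+c$. Let $B$ be the hyperbolic disk in $V_a$ with center $x$ and hyperbolic area $12\pi/\varepsilon$. Set $n:=j+a$, and suppose that the conclusion fails.

By Lemma~\ref{lem:cost}, the map $\f{j}\colon\Omega_n(x)\to V_a$ has loss at most $\tau^2$ at $x$. Hence the inclusion $\Omega_n(x)\subset V_a$ has loss at most $\tau^2+\log\Lambda$. We choose $\tau$ and $\Lambda-1$ small, depending only on $\varepsilon$. Lemma~\ref{lem:landau} then gives
\begin{equation}\label{eq:B}
B\subset\Omega_n(x),\qquad \rho_n\leq(1+\varepsilon)\rho_a\ \text{ on }B,\qquad \f{j}\text{ is injective on }B .
\end{equation}

Let $A_b$ and $A_b^*$ denote area with respect to $\rho_b$ and $\rho_b^*$. Let $I$ be the set of integers $m$ with $a\leq m<6a/5$. It has at least $a/5$ elements, all smaller than $j$ because $j\geq6q(a)$. By \eqref{eq:cover} and injectivity, each $m\in I$ satisfies
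\begin{equation}\label{eq:telescope}
A_m(B)-A_0(\f{m}(B))=\sum_{b=0}^{m-1}(A_b^*-A_b)\big(\f{(m-b)}(B)\big).
\end{equation}
For fixed $b$, the sets $\f{(m-b)}(B)$ with $m\in I$ and $m>b$ are pairwise disjoint. Indeed, $\f{j}(B)\subset V_a$, so a point in two of these sets would visit $V_a$ at two times less than $a/5$ apart.

Now sum \eqref{eq:telescope} over $m\in I$. By Lemma~\ref{lem:cost}(3), each $b$ contributes at most $2\pi$, and fewer than $6a/5$ values of $b$ occur. So there is $m\in I$ with
\[
A_m(B)-A_0(\f{m}(B))\leq12\pi=\varepsilon A_a(B)\leq\varepsilon A_m(B).
\]
Hence some $y\in B$ satisfies
\[
\rho_0(y_m)\,|(\f{m})'(y)|\geq\sqrt{1-\varepsilon}\;\rho_m(y).
\]
On the other hand, the Schwarz lemma and \eqref{eq:B} give
\[
\rho_{n-m}(y_m)\,|(\f{m})'(y)|\leq\rho_n(y)\leq(1+\varepsilon)\rho_m(y).
\]
Thus $\rho_{n-m}(y_m)<(1+c)\rho_0(y_m)$. But $y_m$ reaches $V_a$ after $j-m$ steps, and $n-m=(j-m)+a$. This contradicts Proposition~\ref{pro:top}.
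\end{proof}

\begin{Def}[Core]
The \emph{core} of a good depth $a$ is the set $D_a:=\{t_a>\tau\}$. It is a hyperbolic disk in $V_a$ around $0$ whose radius does not depend on $a$.
\end{Def}

\begin{Cor}[Losses decay geometrically]\label{cor:decay}
There are $C_2>0$ and $\theta\in(0,1)$ with the following property. Let $a$ be good, let $x\notin\Gamma_n$, and let $j\leq n-a$. Assume that $x_1,\dots,x_j\notin D_a$. Let $i_1>i_2>\dots$ be the times in $[1,j]$ at which the orbit of $x$ visits $V_a$. Then
\[
\ell_{n-i_k}(x_{i_k})\leq C_2\theta^k\qquad\text{for all }k .
\]
At all other times $i\in[1,j]$, we have $\ell_{n-i}(x_i)=0$.
\end{Cor}

\begin{proof}
The last claim holds because $V_{n-i}\subset V_a$. Set $u:=x_{i_k}$ and $b:=n-i_k$. We may assume $u\in V_b$. Apply Theorem~\ref{thm:expansion} to consecutive blocks of six returns. Together with the Schwarz lemma, this gives
\[
s:=\rho_a(u)/\rho_b(u)\leq\Lambda^{-\lfloor(k-1)/6\rfloor}.
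\]
Identify $V_a$ with $\D$ so that $u$ corresponds to the origin. The singular value then has modulus $e^{-t_a(u)}\geq1/2$. The Riemann map from $\D$ onto $V_b$ that fixes the origin has derivative of modulus $s$ there. It sends a point of modulus $e^{-t_b(u)}$ to the singular value. By Koebe's growth theorem, $(1-e^{-t_b(u)})^2\leq2s$. Since $t_b(u)\leq1/2$, it follows that $\ell_b(u)\leq t_b(u)^2/6\leq s$.
\end{proof}

\section{Logarithmic charts: entering the core}
\label{sec:charts}

\begin{Pro}[Almost every orbit enters the core]\label{pro:ae}
For every good depth $a$, the set $K_a:=\{x\colon x_i\notin D_a\text{ for all }i\geq1\}$ has zero area.
\end{Pro}

\begin{proof}
In this proof, constants may depend on $a$. The set $K_a$ is closed, forward invariant, $2\pi\ii$-periodic, and contained in a right half plane. By Montel's theorem it is nowhere dense.

We first show that for each $\delta\in(0,1)$, the complement of $K_a$ fills a definite proportion of every disk of radius $\delta$. For disks that are not far to the right, this follows from compactness and periodicity. For the same reason, it holds for squares of side $2\pi$ that are not far to the right. It also holds for the remaining such squares, since a third of each is mapped far to the left. Finally, a disk of radius $\delta$ far to the right is mapped with bounded distortion onto a set that is mostly covered by such squares.

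Let $x\in K_a$ be non-escaping and outside $\bigcup_n\Gamma_n$. By Proposition~\ref{pro:standard}(2), almost every point of $K_a$ is of this kind. We claim that $\dist(x_n,\Gamma)$ does not tend to $0$. If it did, the orbit would be bounded, since an orbit that stays near $\Gamma$ escapes once it is large. Its accumulation set would be a compact invariant subset of $\Gamma$, so it would consist of repelling landing points. Then the orbit would land on one of them, a contradiction.

The loss of $\f{n}\colon\Omega_n(x)\to\Omega_0(x_n)$ at $x$ is bounded independently of $n$. For the first $n-a$ steps this follows from Corollary~\ref{cor:decay}. Each of the last $a$ steps has bounded loss because the orbit stays away from $0$. By Lemma~\ref{lem:landau}, there are $\delta>0$ and infinitely many $n$ for which $D(x_n,2\delta)$ pulls back univalently into a hyperbolic disk of bounded radius around $x$ in $\Omega_n(x)$. By \eqref{eq:dense}, these pullbacks shrink to $x$. By Koebe's distortion theorem, $x$ is not a density point of $K_a$.
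\end{proof}

\begin{Def}[Logarithmic charts]
Let $a$ be good, let $1\leq j\leq n-a$, and let $y$ be a point with $y_j\in V_{n-j}$ and $y_1,\dots,y_{j-1}\notin D_a$. Set $t:=t_{n-j}(y_j)$ and rotate $\chi_{n-j}$ so that $\chi_{n-j}(y_j)=e^{-t}$. Let $h\colon\D\to\Omega_n(y)$ be conformal with $h(0)=y$. The \emph{logarithmic chart} of $y$ at time $j$ and depth $n$ is the holomorphic map $G\colon\D\to\HH$ defined by
\begin{equation}\label{eq:chart}
\chi_{n-j}\circ\f{j}\circ h=\exp(-tG),\qquad G(0)=1 .
\end{equation}
\end{Def}

Thus $G$ is $\f{(j-1)}\circ h$ followed by a conformal map from $f^{-1}(V_{n-j})$ onto $\HH$. The orbit of $y$ may visit $V_a$ arbitrarily often before time $j$, so there is no bound on the number of singular values of $G$. The next proposition shows that limits of charts still have a large image. Its proof uses the following elementary fact.

\begin{Lem}[Short paths between punctures]\label{lem:paths}
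For each $M\geq1$ there is $C$ such that the following holds for all large $N$. Let $S\subset\HH$ have at most $N$ points. Let $u,v\in\HH$ have modulus at most $MN$, real part in $[1/M,M]$, and distance at least $1/N$ from $S$. Then $u$ and $v$ have hyperbolic distance at most $C\sqrt N\log N$ in $\HH\setminus S$.
\end{Lem}

\begin{proof}
Choose $\omega$ uniformly at random in the square $[N,2N]\times[0,N]$. It suffices to bound the expected length of the segment $\zeta(s)=u+s(\omega-u)$, $s\in[0,1]$; the same bound applies to $v$. We have $|\zeta'|=O(N)$, and the hyperbolic density is at most $2/\Re\zeta+2/\dist(\zeta,S)$.

The first term contributes $O(\log N)$. For a suitable $s_0$ comparable to $N^{-2}$, the second term contributes $O(1)$ on $[0,s_0]$. The integral of $1/\dist(\cdot,S)$ over a square of side $r$ is at most $2\pi Nd+r^2/d$ for every $d>0$. Taking $d=r/\sqrt N$, we see that its mean is $O(\sqrt N/r)$. Since $\zeta(s)$ is uniformly distributed in a square of side $sN$, the expected contribution of $[s_0,1]$ is $O\big(\int_{s_0}^1\sqrt N\,ds/s\big)=O(\sqrt N\log N)$.
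\end{proof}

\begin{Pro}[Limits of charts take many values]\label{pro:limits}
Let $G$ be a locally uniform limit of logarithmic charts $G_k$, possibly for different good depths. Then $G$ is locally injective. For all $w\in\HH$ and $T>0$, the image $G(\D)$ contains $w+\ii mT$ for infinitely many positive integers $m$.
\end{Pro}

\begin{proof}
By Corollary~\ref{cor:decay}, the losses of the $G_k$ at $0$ are bounded, so $G$ is non-constant. The $G_k$ have no critical points, so neither has $G$. There is a disk $\Delta\subset D(1,1/2)$ around $1$ that is contained in $G_k(D(0,1/2))$ for all large $k$.

Fix a large $N$. Consider one chart $G_k$, with data $y,j,n,h$, and let $i_1>i_2>\dots$ be the visits to $V_a$ in $[1,j-1]$. Set $l:=i_{N+1}$, or $l:=0$ if there are at most $N$ visits. Write $\Omega':=\Omega_{n-l}(y_l)$ and factor
\[
G_k=\Phi\circ\Psi,\qquad \Psi:=\f{l}\circ h\colon\D\to\Omega',\qquad\Phi\colon\Omega'\to\HH .
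\]
By Corollary~\ref{cor:decay}, the loss of $\Psi$ at $0$ is at most $L_N:=C_2\theta^N/(1-\theta)$. The map $\Phi$ is a composition of conformal isomorphisms and at most $N$ universal coverings of once-punctured pieces. So it is a covering over $\HH\setminus S$, for a set $S$ of at most $N$ points.

For large $N$, there are $u\in\Delta$ and $v=w+\ii mT$ with $N\leq m\leq2N$ that both have distance at least $1/N$ from $S$. Join them by a path as in Lemma~\ref{lem:paths}. Lift this path under $\Phi$, starting in $\Psi(D(0,1/2))$. This gives a point of $\Phi^{-1}(v)$ at hyperbolic distance $O(\sqrt N\log N)$ from $y_l$ in $\Omega'$, with a constant independent of $N$ and $k$.

On the other hand, $R_2(L_N)$ grows linearly in $N$. So for large $N$, Lemma~\ref{lem:landau} shows that $G_k$ takes the value $v$ within hyperbolic distance $R_1(L_N)$ of $0$. Pass to a subsequence on which $m$ is constant and let $k\to\infty$. We obtain $w+\ii mT\in G(\D)$ with $m\geq N$.
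\end{proof}

\section{Absence of invariant line fields}
\label{sec:linefields}

Near a typical point, a line field is almost constant. We will see that this forces the chart of any nearby first entry into the core to look like a conformal map from a Euclidean half plane. Deeper inside this half plane, there is a first entry at a much larger scale. So we start with an entry of almost maximal scale and reach a contradiction.

\begin{Thm}[No invariant line fields]\label{thm:nilf}
The map $f$ has no invariant line field.
\end{Thm}

\begin{proof}
Let $\mu$ be an invariant line field, and let $z$ be a point of approximate continuity of $\mu$ with $\mu(z)\neq0$.

Let $a$ be good. For $x\notin K_a$, let $j(x)\geq1$ be the first time with $x_{j(x)}\in D_a$. Define the \emph{scale} of $x$ as
\[
s(x):=1/\rho_{j(x)+a}(x).
\]
Call $x\notin K_a$ \emph{admissible} if $|x-z|\leq\min\{1,2s(x)\}$. By Proposition~\ref{pro:ae}, we may assume that $z$ lies in no $K_a$, so $z$ itself is admissible. Choose an admissible point $y$ whose scale $s=s(y)$ is more than half the supremum of all admissible scales. Set $j:=j(y)$, $n:=j+a$, and $t:=t_a(y_j)>\tau$. All these objects depend on $a$.

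We now let $a\to\infty$ through good depths, passing to subsequences freely. Since $s\leq2\dist(y,\Gamma_a)$, we have $s\to0$ by \eqref{eq:dense}. Let $G_a$ be the logarithmic chart of $y$ at time $j$ and depth $n$, with Riemann map $h_a\colon\D\to\Omega_n(y)$. We may assume that locally uniformly
\[
G_a\to G\qquad\text{and}\qquad(h_a-y)/s\to h ,
\]
where $h$ is univalent with $h(0)=0$.

Let $\nu_a$ be the pullback of $\mu$ to $\HH$ under $w\mapsto\chi_a^{-1}(e^{-tw})$. It has period $2\pi\ii/t$. Hence it has a period $\ii T_a$ with $T_a\in[2\pi/\tau,4\pi/\tau]$, and we may assume $T_a\to T$. By invariance, $G_a^*\nu_a=h_a^*\mu$. Since $|y-z|\leq2s$, approximate continuity gives
\begin{equation}\label{eq:measure}
G_a^*\nu_a\to\mu(z)\,\overline{h'}/h'\qquad\text{locally in measure on }\D .
\end{equation}
\smallskip

\textbf{Claim 1.} There is a locally injective holomorphic map $\psi\colon\HH\to\C$ such that $\psi\circ G=h$ and $\psi''/\psi'$ has period $\ii T$. In particular, $G$ is injective.
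\smallskip

By \eqref{eq:measure}, near each point of $G(\D)$ the line fields $\nu_a$ converge in measure to $\mu(z)\overline{\psi'}/\psi'$, where $\psi$ is a local branch of $h\circ G^{-1}$. By Proposition~\ref{pro:limits}, each point of $\HH$ has a translate by a multiple of $\ii T$ in $G(\D)$. Using the periodicity of $\nu_a$, we conclude that $\nu_a$ converges locally in measure on all of $\HH$. The limit $\nu$ has period $\ii T$, and it is locally of the form $\mu(z)\overline{\psi'}/\psi'$ with $\psi$ conformal.

Locally, $\nu$ determines $\psi$ up to replacing it by $\alpha\psi+\beta$ with real $\alpha\neq0$. Since $\HH$ is simply connected, the germ of $h\circ G^{-1}$ at $1$ extends to a locally injective map $\psi$ on $\HH$ with $\nu=\mu(z)\overline{\psi'}/\psi'$. By the identity theorem, $\psi\circ G=h$. The function $\psi''/\psi'$ is determined by $\nu$, so it is periodic.\hfill$\triangle$
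\smallskip

\textbf{Claim 2.} The map $G\colon\D\to\HH$ is a conformal isomorphism.
\smallskip

By the Schwarz lemma, it suffices to show that the loss of $G_a$ at $0$ tends to $0$. This loss is $\sum_{i=1}^{j-1}\ell_{n-i}(y_i)$. Suppose that it does not tend to $0$. By Corollary~\ref{cor:decay}, the non-zero terms are dominated by a fixed geometric series, so the largest term does not tend to $0$ either. Thus, along a subsequence, there are times $i=i(a)\in[1,j-1]$ with
\[
t'_a:=t_{n-i}(y_i)\to t'\in(0,\tau].
\]
Let $\tilde G_a$ be the logarithmic chart of $y$ at time $i$ and depth $n$, formed with the same $h_a$. We may assume $\tilde G_a\to\tilde G$. By Proposition~\ref{pro:limits}, there are $u\neq0$ and $m\geq1$ with $\tilde G(u)=1+2\pi\ii m/t'$. By Hurwitz's theorem, there are points $u(a)\to u$ with $\tilde G_a(u(a))=1+2\pi\ii m/t'_a$.

By \eqref{eq:chart}, the points $h_a(u(a))$ and $y$ have the same image under $\f{i}$. Since $i\leq j-1$, it follows that $G_a(u(a))=G_a(0)$. Hence $G(u)=G(0)$, contradicting Claim~1.\hfill$\triangle$
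\smallskip

By the two claims, $\psi=h\circ G^{-1}$ is univalent on $\HH$. Koebe's theorem gives $\psi''(w)/\psi'(w)=O(1/\Re w)$. Being periodic, this function decays exponentially as $\Re w\to+\infty$. So $\psi'(X)$ and $\psi(X)/X$ tend to the same finite non-zero limit as $X\to+\infty$. Fix $X>1$ with
\[
X|\psi'(X)|>10\qquad\text{and}\qquad|\psi(X)|<\tfrac32X|\psi'(X)| .
\]
Set $y':=h_a(G^{-1}(X))$. The hyperbolic density of $h(\D)=\psi(\HH)$ at $\psi(X)$ is $1/(X|\psi'(X)|)$. Therefore
\[
\frac1{s\,\rho_n(y')}\to X|\psi'(X)|\qquad\text{and}\qquad\frac{|y'-y|}{s}\to|\psi(X)| .
\]
For large $a$, we have $t_a(y'_j)=t\,\Re G_a(G^{-1}(X))>\tau$. So $y'$ enters the core at some time $j(y')\leq j$, and
\[
s(y')\geq1/\rho_n(y')>10s,\qquad |y'-z|\leq\tfrac32s(y')+2s\leq2s(y').
\]
Moreover, $|y'-z|=O(s)\to0$. Hence $y'$ is admissible and its scale exceeds $10s$. This contradicts the choice of $y$.
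\end{proof}

\begin{proof}[Proof of the Main Theorem]
The absence of invariant line fields is Theorem~\ref{thm:nilf}. By Proposition~\ref{pro:standard}(3), $\lambda$ lies in no non-hyperbolic component, so it is a limit of hyperbolic parameters. A map in a non-hyperbolic component has only repelling cycles, so it must be renormalizable with respect to every puzzle. As noted after Definition~\ref{def:renorm}, it is then infinitely renormalizable or combinatorially neutral.
\end{proof}

\section{Outlook}
\label{sec:outlook}

Two classes of maps separate our result from density of hyperbolicity. For polynomials, the Yoccoz inequality shows that neutral combinatorics forces a non-repelling cycle. For exponential maps, this question is closely related to Rempe's conjecture \cite{Re1} that every repelling periodic point is the landing point of a periodic ray when the singular value does not escape. For infinitely renormalizable maps, one has to vary the puzzle. The constants in Theorem~\ref{thm:expansion} depend on the puzzle only through Proposition~\ref{pro:top}, so that is where uniformity is needed.

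The Main Theorem is a statement of quasiconformal rigidity: for the maps it covers, every quasiconformal conjugacy to another exponential map is affine. To prove that their fibers in the sense of \cite{RS} are trivial, one also has to show that combinatorially equivalent non-escaping maps are quasiconformally conjugate. Benini \cite{Be2} did this in the combinatorially non-recurrent case. A proof in the recurrent case would show that Hubbard Tree combinatorics determines these maps, as it does in the post-singularly finite setting of \cite{PRS}.

\end{document}
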